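\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage}

\newcommand{\C}{\mathbb{C}}\newcommand{\Q}{\mathbb{Q}}\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}\newcommand{\PP}{\mathbb{P}}
\newcommand{\bA}{\mathbb{A}}\newcommand{\bB}{\mathbb{B}}\newcommand{\bH}{\mathbb{H}}
\newcommand{\bK}{\mathbb{K}}\newcommand{\bM}{\mathbb{M}}\newcommand{\bV}{\mathbb{V}}
\newcommand{\sA}{\mathscr{A}}\newcommand{\sK}{\mathscr{K}}\newcommand{\sL}{\mathscr{L}}
\newcommand{\sM}{\mathscr{M}}\newcommand{\sO}{\mathscr{O}}
\newcommand{\wt}{\widetilde}\newcommand{\sm}{\mathrm{sm}}
\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\rk}{rk}

\newtheorem{thmx}{Theorem}\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corox}[thmx]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
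\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{The Shafarevich conjecture for pluricanonical divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a smooth projective variety $Y$ over a number field carries, for each $d\geq1$, only finitely many $d$-canonical divisors with good reduction outside a given finite set of places. No further hypothesis on $Y$ is needed. The same finiteness holds in any linear system $|L|$ for which $K_Y\sim_\Q N+aL$, with $N$ an effective integral divisor and $a\geq0$. In particular, it holds in every linear system on a variety of Picard number one that is not Fano.
\end{abstract}

\maketitle

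\section{\bf Introduction}

This paper proves finiteness theorems for divisors with good reduction in a fixed projective variety over a number field.

The model for such results is Shafarevich's conjecture, proved by Faltings \cite{Fal83}: over a number field $k$, only finitely many curves of a given genus $g\geq2$ have good reduction outside a finite set of places $S$. Javanpeykar and Loughran \cite{JL} formulated the analogue for complete intersections in projective space and proved it in Hodge level at most one. Lawrence and Venkatesh \cite{LV} used $p$-adic period maps to show that hypersurfaces with good reduction outside $S$ are not Zariski dense when their dimension and degree are large.

Finiteness is harder than non-density, because one must control the monodromy over every subvariety of the parameter space. Lawrence and Sawin \cite{LS} achieved this for ample divisors in abelian varieties of dimension at least $4$, and in dimension $3$ under a numerical condition. Their proof relies on the group law and on the many rank one local systems of an abelian variety. For hyperplane sections of curves, Chen, Garcia-Fritz, Mathur and Pasten \cite{CGMP} deduced finiteness from the theorems of Siegel and Faltings.

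For a line bundle $\sL$ on a smooth projective variety $Y$, let $|\sL|^{\sm}\subset|\sL|$ be the open set of smooth, possibly disconnected, divisors. Divisors with good reduction outside $S$ are integral points of $|\sL|^{\sm}$, so the results above lead to the following problem.

\begin{question}\label{q}
For which pairs $(Y,\sL)$ is every set of integral points on $|\sL|^{\sm}$ finite?
\end{question}

One expects the canonical class to play a role. For instance, Viehweg and Zuo \cite{VZ} showed that a fibration over $\PP^1$ whose total space has non-negative Kodaira dimension has at least three singular fibres.

\subsection*{Main contributions}
We answer Question \ref{q} for all pluricanonical systems, and for a wider class of linear systems. Arithmetic hyperbolicity is recalled in Definition \ref{def:ah}.

\begin{thmx}\label{A}
Let $Y$ be a smooth projective variety over a number field $k$, and let $\sL=\sO_Y(L)$ be a line bundle. Suppose that on $Y_{\overline k}$ we have
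\[K_Y\sim_\Q N+aL\]
for an effective integral divisor $N$, possibly zero, and a rational number $a\geq0$. Then $|\sL|^{\sm}$ is arithmetically hyperbolic.
\end{thmx}

\begin{corox}\label{B}
Let $Y$ be any smooth projective $k$-variety, let $d\geq1$, and let $S$ be a finite set of places. Only finitely many divisors in $|dK_Y|$ have good reduction outside $S$.
\end{corox}

\begin{corox}\label{C}
Let $Y$ be a smooth projective $k$-variety of geometric Picard number one that is not Fano. Then $|\sL|^{\sm}$ is arithmetically hyperbolic for every line bundle $\sL$ on $Y$.
\end{corox}

There is no condition on dimension, ampleness or monodromy. Corollary \ref{B} applies, for example, to products of Barlow surfaces, which are simply connected and have no holomorphic forms of positive degree. The case $a=0$ of Theorem \ref{A} includes linear systems on abelian varieties of any dimension. We do not settle the case of hypersurfaces in projective space; see Remark \ref{rem:fano}.

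The proof reduces to comparing two estimates for periods. An infinite set of integral points degenerates at the places of $S$. We first show that the monodromy near each degeneration is Zariski dense in the full monodromy. Otherwise the boundary would split into many pieces in an \'etale cover, contradicting the subspace theorem. This step follows the method of Corvaja and Zannier \cite{CZ02,CZ04}, developed in \cite{Lev,RV}. Covers were used to split an irreducible divisor by Faltings \cite{Fal02} and by Achenjang and Morrow \cite{AM}.

Now let $f$ be a section of $\sL$ and let $\nu$ be an equation of $N$. Then $\omega=\nu f^a$ is a multivalued holomorphic form of top degree. To a cycle in $Y\setminus\{f=0\}$ we attach a \emph{depth}, which measures how closely it must approach $\{f=0\}$ as $f$ degenerates. The periods of the forms $P\omega/f^m$ show that the average depth is at least $1$. On the other hand, $\omega$ is small near $\{f=0\}$. When $a\notin\Z$, a negativity property from Hodge theory and a second use of the subspace theorem show that these two facts are incompatible. The case $a\in\Z$ has a shorter ending.

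\subsection*{Organization}
Section \ref{sec:prelim} fixes notation and collects the results that we quote. Section \ref{sec:proof} proves Theorem \ref{A} and its corollaries.

\section{\bf Conventions and Preliminaries}\label{sec:prelim}

\subsection{Fields and integral points}
Throughout, $k\subset\C$ is a number field and $S$ is a finite set of its places containing the Archimedean ones. Absolute values satisfy the product formula and are normalized so that $\prod_{v'\mid v}|x|_{v'}=|x|_v$ in finite extensions. Varieties are geometrically integral. We write $\lambda_{E,v}$ for a local Weil function of $E$. A sequence of points is \emph{generic} if each proper closed subset contains only finitely many of its terms.

\begin{definition}\label{def:ah}
A subset of $V(k)$ is \emph{integral} if it consists of $\sO_{k,S}$-points of a finite type model of $V$, for some $S$. We call $V$ \emph{arithmetically hyperbolic} if all integral subsets are finite, over every finite extension of $k$.
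\end{definition}

Given a smooth projective model of $Y$ over $\sO_{k,S}$, a divisor has \emph{good reduction outside $S$} if its closure is smooth over $\sO_{k,S}$. Such divisors in $|\sL|$ form an integral subset of $|\sL|^{\sm}(k)$. By the Chevalley--Weil theorem, an integral set lifts along a finite \'etale cover to an integral set over a finite extension.

\begin{lemma}\label{lem:sub}
Let $(x_i)$ be a generic sequence in $V(k)$, let $h_i\to\infty$, and let $R\subset\sO(V)$ be a non-zero finite-dimensional subspace. Suppose that each $g\in R$ has a non-zero constant multiple with values in $\sO_{k,S}$ at all $x_i$, and that $\log|g(x_i)|_v\leq O(h_i)$ for $v\in S$. For each $v\in S$, choose a basis $(g_{v,j})_j$ of $R$. Then
\[\liminf_i\frac1{h_i}\sum_{v\in S}\sum_j\log|g_{v,j}(x_i)|_v\geq0.\]
\end{lemma}

\begin{proof}
The subspace theorem \cite[Corollary 7.2.5]{BG} says the following. Given $\eta>0$ and, for each $v\in S$, independent linear forms $L_{v,1},\dots,L_{v,m}$, the solutions $y\in\sO_{k,S}^m$ of $\prod_{v,j}|L_{v,j}(y)|_v<H(y)^{-\eta}$ lie in finitely many proper subspaces. If the lemma failed, infinitely many of the vectors obtained by evaluating a suitable basis of $R$ at $x_i$ would be such solutions. A non-zero element of $R$ would then vanish at infinitely many $x_i$.
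\end{proof}

\subsection{Boundary valuations}\label{ss:val}
Let $X$ be a smooth projective compactification of $V$ with simple normal crossings boundary. A \emph{boundary valuation} $w$ consists of boundary components $E_1,\dots,E_s$, real weights $w_1,\dots,w_s>0$, and a connected component $Z$ of $\bigcap E_j$, called its \emph{centre}. We allow $s=0$ and $Z=X$; then $w$ is \emph{trivial}.

Near a point of $Z$, take coordinates $z_1,\dots,z_e$ adapted to the boundary, with $E_j=\{z_j=0\}$ for $j\leq s$. Put $w_j=0$ for $j>s$. A \emph{Nilsson function} is a finite sum $g=\sum_Jg_J(\log z)^J$, where the logarithms are those of boundary coordinates and the $g_J$ are meromorphic with poles on the boundary. Define $w(g)$ to be the least value of $\sum w_j\alpha_j$ over the monomials $z^\alpha$ that occur in some $g_J$. This number is independent of the coordinates and of the branch, and it is unchanged by analytic continuation along $Z$. On rational functions, $w$ is the usual monomial valuation.

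Consider the arcs $x_c(t)=(c_1t^{w_1},\dots,c_et^{w_e})$ for small $t>0$. We have $g(x_c(t))=t^{w(g)}(Q_c(\log t)+o(1))$, where the polynomial $Q_c$ is non-zero for general $c$. Therefore
\begin{equation}\label{eq:arc}
g(x_c(t))=O(t^\rho)\ \text{ for all $c$ in a non-empty open set}\quad\Longrightarrow\quad w(g)\geq\rho.
\end{equation}

For a flat bundle with unipotent local monodromy, a meromorphic section $\sigma$ of the canonical extension has Nilsson functions as its flat coordinates. We write $w(\sigma)$ for the minimum of $w$ on these coordinates. A frame of the canonical extension gives the same minimum.

\subsection{Weighted vector spaces}\label{ss:wt}
A \emph{weight} on a finite-dimensional complex vector space $T$ is a function $\delta\colon T\setminus\{0\}\to\R\cup\{\infty\}$ such that each set $\{\delta\leq\kappa\}\cup\{0\}$ is a subspace. A basis $(t_j)$ of a subspace $T'$ is \emph{adapted} if it contains a basis of each step of the induced filtration. We then put $\deg_\delta T'=\sum\delta(t_j)$. Note that the $j$-th coordinate functional on $T'$ extends to a functional on $T$ that kills every vector of weight less than $\delta(t_j)$. A real-valued weight induces one on $T^{\otimes q}$, by adding weights on tensor products of an adapted basis.

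We use the following form of the Faltings--W\"ustholz theorem that tensor products of semistable multifiltered spaces are semistable.

\begin{theorem}[{\cite[Theorem 4.1]{FW}}]\label{thm:FW}
Let $(o_v)_{v\in S}$ be real-valued weights on $T$, and suppose that $\sum_v\deg_{o_v}T'\geq c\dim T'$ for all subspaces $T'\subset T$. Then $\sum_v\deg_{o_v}T''\geq qc\dim T''$ for all subspaces $T''\subset T^{\otimes q}$.
\end{theorem}

\subsection{Variations of Hodge structure}
Gauss--Manin connections have regular singularities and quasi-unipotent local monodromy \cite{Del70}. When the local monodromy is unipotent, periods of algebraic de Rham classes are therefore Nilsson functions. We also need Deligne's semisimplicity theorems.

\begin{theorem}[{\cite[4.2.9]{Del71}, \cite[1.13]{Del87}}]\label{thm:Del}
Let $\bV$ be a direct summand, as a complex variation, of a polarizable $\Z$-variation of Hodge structure on a smooth quasi-projective variety. The identity component of its algebraic monodromy group is semisimple. Moreover $\bV=\bigoplus_j\bA_j\otimes T_j$, where the $\bA_j$ are polarized complex variations whose local systems are irreducible and pairwise non-isomorphic, and the $T_j$ are constant complex Hodge structures.
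\end{theorem}

Let $\sA_j=\bA_j\otimes\sO$, and let $\sA_j^+$ be the smallest non-zero step of its Hodge filtration. Up to sign, the polarization is a flat non-degenerate Hermitian form $\psi_j$ that is positive definite on $\sA_j^+$. If $F^{p+1}\bV=0$, then
\begin{equation}\label{eq:top}
F^p(\bV\otimes\sO)=\bigoplus_j\sA_j^+\otimes T_j^+
\end{equation}
for certain subspaces $T_j^+\subset T_j$.

\section{\bf Proof of Theorem \ref{A}}\label{sec:proof}

We first fix notation and prove several lemmas. The theorem and its corollaries are proved at the end of the section. We enlarge $k$ and $S$ as needed, put $n=\dim Y$, and assume that $\dim|\sL|>0$.

\subsection{The form $\omega$}
Suppose first that $a\in\Z$. Adding a multiple of a member of $|\sL|$ to $N$, we may take $a=0$. The torsion class $K_Y-N$ becomes trivial on a finite \'etale cover, and pullback to that cover is injective on divisors and preserves smoothness. It thus suffices to treat two cases:
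\[\text{(I) }\ a=0\text{ and }K_Y\sim N;\qquad\qquad\text{(II) }\ a>0\text{ and }a\notin\Z.\]
Put $\sM=\sO_Y(K_Y-N)$. Write $a=b/r$ so that $\sM^r\cong\sL^b$, taking $r=1$ in Case (I). Let $\nu$ be the canonical section of $\sO_Y(N)$.

Let $\mathcal C\subset H^0(Y,\sL)\setminus\{0\}$ be the cone over $|\sL|^{\sm}$. For $f\in\mathcal C$, let $\wt Y_f\to Y$ be the normalization of the cover $y^r=f^b$ in $\sM$. Let $\wt D_f$ be the reduced preimage of $\{f=0\}$, and let $\wt U_f$ be its complement. The pairs $(\wt Y_f,\wt D_f)$, which may be disconnected, form a smooth projective family over $\mathcal C$. They carry the holomorphic $n$-form
\[\omega=\nu y.\]
Consider the local system $\bH$ with fibres
\[H^n(\wt Y_f,\wt D_f;\C)=H^n_c(\wt U_f,\C)\cong H_n(\wt U_f,\C).\]
The form $\omega$ restricts to zero on $\wt D_f$, so it defines a section of $\bH\otimes\sO$. The dual $\bH^\vee$ has fibres $H_n(\wt Y_f,\wt D_f;\C)$, and $\langle\theta,\omega\rangle=\int_\theta\omega$.

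For a flat local section $\gamma$ of $\bH$ and $P\in H^0(Y,\sL^m)$, define the \emph{moment}
\[I_\gamma(P)=\int_{\wt U_f}\frac{P\omega}{f^m}\wedge\overline\gamma.\]
It is holomorphic in $f$ and conjugate-linear in $\gamma$. Up to sign, it is the integral of $P\omega/f^m$ over a compact cycle representing $\overline\gamma$.

\subsection{Valuations attached to a sequence of integral points}
Suppose from now on that $|\sL|^{\sm}$ has an infinite integral set. We may assume that $\sO_{k,S}$ is principal, and represent the points by primitive vectors $f_i$. These form an integral subset of $\mathcal C(k)$. Let $h_i\to\infty$ be their projective heights. By Dirichlet's unit theorem, we may scale $f_i$ by an $S$-unit so that its affine height is $h_i+O(1)$.

Choose a positive-dimensional component of the Zariski closure of $\{f_i\}$ in $\mathcal C$. Resolve its singularities and pass to a finite \'etale cover. After taking a subsequence, we obtain a smooth variety $V$, a generically finite map $x\mapsto f_x$ from $V$ to $\mathcal C$, and a generic sequence of $S$-integral points $x_i\in V(k)$ above the $f_i$. We choose the cover so that the monodromy group $\Gamma$ of $\bH$ on $V$ has connected Zariski closure $G$, and is trivial modulo $3$ on the integral lattice. All local monodromies are then unipotent.

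Let $X$ be a compactification as in \S\ref{ss:val} on which $V\to|\sL|$ extends to a morphism. We assume that all boundary strata are geometrically irreducible. The coordinates of $f_x$ are regular on $V$ and define a generically finite map, so there is a big effective divisor $B$ supported on the boundary. We write $w(f)$ for the minimum of $w$ on these coordinates.

\begin{lemma}\label{lem:val}
After passing to a subsequence, there are boundary valuations $(w_v)_{v\in S}$, with centres $Z_v$, that have the following properties.
\begin{enumerate}
\item $\sum_vw_v(f)=-1$.
\item For every non-zero finite-dimensional subspace $R\subset\sO(V_\C)$ and all bases $(g_{v,j})_j$ of $R$, we have $\sum_v\sum_jw_v(g_{v,j})\leq0$.
\item If $w_v$ is not trivial, then $\lambda_{Z_v,v}(x_i)\geq ch_i$ for some $c>0$ and all large $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $x\mapsto f_x$ is generically finite and $(x_i)$ is generic, every height on $X$ is $O(h_i)$ at $x_i$. Hence $\lambda_{E,v}(x_i)=O(h_i)$ for each boundary component $E$. We may assume that all ratios $\lambda_{E,v}(x_i)/h_i$ converge, and that $x_i$ converges to a point $p_v\in X(k_v)$. The components with positive limit contain $p_v$. Use these limits as the weights of $w_v$, and take the centre through $p_v$. This gives (3).

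Near $p_v$, the vector $f$ is a monomial in the boundary coordinates times a nowhere vanishing vector. Thus $\log\|f_i\|_v=-w_v(f)h_i+o(h_i)$. Summing over $S$ gives (1), because $f_i$ is primitive.

Near $p_v$, a function $g\in\sO(V)$ is a finite combination, with regular coefficients, of boundary monomials of weight at least $w_v(g)$. Hence $\log|g(x_i)|_v\leq-w_v(g)h_i+o(h_i)$. Lemma \ref{lem:sub} now gives (2) for data defined over $k$. It also does so over a finite extension, where $w_v$ is replaced by positive multiples of itself whose sum is $w_v$.

In general, $R\subset R_0\otimes\C$ for a finite-dimensional $k$-space $R_0\subset\sO(V)$, and the filtrations of $R_0\otimes\C$ by the $w_v$ are defined over $k$. Subspaces equipped with bases of prescribed valuations form a constructible set over $k$. A counterexample over $\C$ would thus give one over $\overline k$.
\end{proof}

\begin{prop}\label{prop:dense}
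Let $\mathcal U$ be a connected open neighbourhood of $Z_v(\C)$ in $X(\C)$. The image of $\pi_1(\mathcal U\cap V)$ is Zariski dense in $G$. Consequently, every sub-local system of $\bH|_{\mathcal U\cap V}$ extends to a sub-local system of $\bH$ on $V$.
\end{prop}

\begin{proof}
We may assume that $w_v$ is not trivial. Suppose that the image $\Lambda$ is not dense. Choose an integral polynomial $Q$ that vanishes on $\Lambda$ but not on $G$.

We claim that the index of $\Lambda$ in $\Gamma$ modulo $M$ is unbounded as $M$ varies. Otherwise it is maximal at some $M_0$. For every multiple $M$ of $M_0$, the image of $\Lambda$ modulo $M$ then contains that of the congruence subgroup $\Gamma(M_0)$. So $Q$ vanishes on $\Gamma(M_0)$. This is impossible, since $\Gamma(M_0)$ is dense in the connected group $G$.

Let $X^\sharp$ be the blow-up of $X$ along $Z_v$, and let $E$ be the preimage of $Z_v$. We still write $B$ for the pullback of $B$. By Lemma \ref{lem:val}(3), we can fix an integer $t\geq1$ such that, for all large $i$,
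\begin{equation}\label{eq:t}
\sum_{u\in S}\lambda_{B,u}(x_i)-\frac t2\lambda_{E,v}(x_i)\leq-h_i.
\end{equation}
Let $\pi\colon X'\to X^\sharp$ be the normalization in a Galois congruence cover of $V$, and let $s$ be the index of $\Lambda$ in its group. The preimage of $\mathcal U$ in $X'$ has $s$ connected components. Hence $\pi^*E=E'_1+\dots+E'_s$, where the $E'_j$ are disjoint Cartier divisors that the group permutes transitively.

Put $e=\dim V$ and $R_m=H^0(X',m\pi^*B)$. Then $\dim R_m\sim\deg(\pi)\vol(B)m^e/e!$. Fix an ample divisor $A$ on $X^\sharp$ with $A$, $A-B$ and $A+E$ very ample. The codimension of $H^0(m\pi^*B-tmE'_j)$ in $R_m$ is at most
\[
\frac1s\sum_{l=0}^{tm-1}h^0\big(\pi^*E,\pi^*(mB-lE)\big)\leq\frac{tm}s\,h^0\big(\pi^*E,(1+t)m\,\pi^*A\big)\leq\frac{C\deg\pi}s\,m^e+o(m^e),
\]
where $C$ does not depend on $\pi$. Take $s$ large and then $m$ large, so that this codimension is at most $\frac12\dim R_m$.

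Lift the $x_i$ to points $x_i'$ over a fixed number field, over which all these objects are defined. The $E'_j$ are disjoint. So, after passing to a subsequence, for each $v'\mid v$ there is an index $j$ with $\lambda_{E'_j,v'}(x_i')=\lambda_{\pi^*E,v'}(x'_i)+O(1)$. At $v'$, choose a basis of $R_m$ of which at least half lies in $H^0(m\pi^*B-tmE'_j)$. At the other places above $S$, choose any basis. Regard the elements of $R_m$ as regular functions on $\pi^{-1}(V)$. By \eqref{eq:t}, the double sum in Lemma \ref{lem:sub} is at most $-m\dim(R_m)h_i+O(1)$, a contradiction.
\end{proof}

\subsection{Depth of cycles}
Fix Hermitian metrics on $\sL$ and $\sO_Y(K_Y)$, and write $\|f\|=\sup_Y|f|$. On a real $n$-dimensional submanifold of $Y(\C)$, let $\mu$ be the measure obtained by restricting an $(n,0)$-form of norm one and taking its absolute value. The positive exponent in the next lemma supplies the final contradiction in Case (II).

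\begin{lemma}\label{lem:mass}
There is an $\varepsilon>0$ with the following property. For each semialgebraic family of subsets $\Sigma\subset Y(\C)$ of real dimension at most $n$, there is a constant $C$ such that
\[\mu(\Sigma)\leq C\tau^\varepsilon\]
whenever $0<\tau\leq1$ and some $f\in\mathcal C$ satisfies $|f|\leq\tau\|f\|$ on $\Sigma$.
\end{lemma}

\begin{proof}
Normalize $\|f\|=1$. By compactness and Weierstrass preparation, we may work in one of finitely many charts of $\{\|f\|=1\}\times Y(\C)$. There we have bounded coordinates $z=(z',z_n)$ on $Y$, and $|f|$ is comparable to $\prod_{j=1}^m|z_n-\rho_j(z',f)|$. We choose the roots $\rho_j$ to be definable in the o-minimal structure $\R_{\mathrm{an}}$.

Suppose that $m\geq1$. Partition $\Sigma$ into a bounded number of definable $C^1$ cells, on each of which some $\rho=\rho_j$ is $C^1$ and satisfies $|z_n-\rho|=O(\tau^{1/m})$. The map $(z',\rho)$ sends the cell into the smooth hypersurface $\{f=0\}$, on which $dz_1\wedge\dots\wedge dz_n$ vanishes. Therefore, on the cell,
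\[dz_1\wedge\dots\wedge dz_n=dz_1\wedge\dots\wedge dz_{n-1}\wedge d(z_n-\rho).\]
Expand the right side in real and imaginary parts. Each term is the Jacobian of a definable map to a box in $\R^n$ of volume $O(\tau^{1/m})$. The finite fibres of these maps have uniformly bounded cardinality \cite{vdD}, so the area formula gives the bound $O(\tau^{1/m})$.

If $m=0$ and $\Sigma$ meets the chart, then $\tau$ is bounded below. The same argument with $\rho=0$ gives the bound $O(1)$.
\end{proof}

\begin{definition}
Let $\gamma$ be a multivalued flat section of $\bH$ near a point of $Z_v$. Its \emph{depth} $\delta_v(\gamma)\in[0,\infty]$ is the infimum of the numbers $\kappa\geq0$ for which there is a constant $C$ with
\[w_v(I_\gamma(P))\geq-m\big(\kappa+w_v(f)\big)-C\qquad\text{for all $m\geq0$ and }P\in H^0(Y,\sL^m).\]
\end{definition}

Depth is a weight, and it is unchanged by continuation along $Z_v$. Thus the subspaces $\{\delta_v\leq\kappa\}$ form sub-local systems near $Z_v$. By Proposition \ref{prop:dense}, they extend to sub-local systems $\bH_{v,\kappa}\subset\bH$ on all of $V$.

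\begin{lemma}\label{lem:small}
Let $\theta$ be a multivalued flat section of $\bH^\vee$. Then $w_v(\langle\theta,\omega\rangle)\geq aw_v(f)$. If $\theta$ annihilates $\bH_{v,\kappa}$, then
\[w_v(\langle\theta,\omega\rangle)\geq aw_v(f)+(a+\varepsilon)\kappa.\]
\end{lemma}

\begin{proof}
If $w_v$ is trivial, then $\bH_{v,0}=\bH$ and there is nothing to prove. Otherwise, for $x\in V(\C)$ and $0<\tau\leq1$, let $W_{x,\tau}\subset\wt Y_x$ be the closed set where $|f_x|\leq\tau\|f_x\|$. By Hardt's theorem \cite{Har}, $V(\C)\times(0,1]$ has a finite semialgebraic partition over whose pieces the triples $(\wt Y_x,W_{x,\tau},\wt D_x)$ are semialgebraically trivial.

Consider the arcs $x_c(t)$ of \S\ref{ss:val}. The map $(c,t)\mapsto(x_c(t),t^\kappa)$ is definable in the o-minimal structure $\R_{\mathrm{an},\exp}$ \cite{vdDM}. By cell decomposition, it sends $\Theta\times(0,t_0)$ into a single piece, for some open ball $\Theta$ and some $t_0>0$. We transport chains by the trivialization over this piece. Along the arcs, $\|f\|$ is comparable to $t^{w_v(f)}$. Also, $\omega$ has pointwise norm $O(|f|^a)$ as a form on $Y$.

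Let $\gamma$ be represented by a compact cycle in $\wt Y\setminus W$. The transported cycles have bounded measure, by Lemma \ref{lem:mass} with $\tau=1$. Hence
\[I_\gamma(P)=O\big(\|f\|^{a-m}t^{-m\kappa}\big),\]
and \eqref{eq:arc} gives $\gamma\in\bH_{v,\kappa}$.

These classes $\gamma$ form the image of the first map in the exact sequence
\[H^n(\wt Y,W)\to H^n(\wt Y,\wt D)\to H^n(W,\wt D).\]
So if $\theta$ annihilates $\bH_{v,\kappa}$, it is represented by a relative cycle of $(W,\wt D)$. Lemma \ref{lem:mass} then gives $\langle\theta,\omega\rangle=O(\|f\|^at^{(a+\varepsilon)\kappa})$, and we conclude by \eqref{eq:arc}. For the first assertion, take $\kappa=0$. Then $W=\wt Y$, so every $\theta$ is represented in this way.
\end{proof}

For fixed $m$, the classes of the forms $P\omega/f^m$ span a coherent subsheaf of the de Rham bundle with fibres $H^n(\wt U_x)$. These subsheaves increase with $m$, so they are eventually constant. For a tangent vector $\xi$ to $V$, which we also view in $H^0(Y,\sL)$, we have
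\begin{equation}\label{eq:der}
\nabla_\xi\frac{P\omega}{f^m}=(a-m)\frac{\xi P\omega}{f^{m+1}}.
\end{equation}
The limiting subsheaf is therefore $\bM\otimes\sO$ for a sub-local system $\bM$. We pair $\bM$ with $\bH$ by $\int\alpha\wedge\overline\gamma$.

\begin{lemma}\label{lem:deep}
Let $\bB\subset\bH$ be a sub-local system with trivial determinant, no non-zero vector of which is orthogonal to $\bM$. Then
\[\sum_{v\in S}\deg_{\delta_v}\bB\geq\rk\bB.\]
\end{lemma}

\begin{proof}
We may assume that $l=\rk\bB>0$ and that all depths on $\bB$ are finite. For every large $m$, there are $P_1,\dots,P_l\in H^0(Y,\sL^m)$ such that $\Phi_m=\det(I_{\gamma_i}(P_j))$ is not identically zero, where $(\gamma_i)$ is a flat basis of $\bB$. This function is single-valued and is a Nilsson function along the boundary. It thus belongs to $\sO(V_\C)$.

Let $\eta>0$. Computing $\Phi_m$, up to a constant, in a basis adapted to $\delta_v$ gives
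\[w_v(\Phi_m)\geq-m\big(\deg_{\delta_v}\bB+lw_v(f)+\eta\big)-C,\]
with $C$ independent of $m$. By Lemma \ref{lem:val}, $\sum_vw_v(\Phi_m)\leq0$ and $\sum_vw_v(f)=-1$. Let $m\to\infty$, and then $\eta\to0$.
\end{proof}

\subsection{Conclusion}
We can now prove the statements of the introduction.

\begin{theorem}[= Theorem \ref{A}]
If $K_Y\sim_\Q N+aL$, with $N$ effective and integral and $a\geq0$, then $|\sL|^{\sm}$ is arithmetically hyperbolic.
\end{theorem}

\begin{proof}
We derive a contradiction from the sequence $(x_i)$, beginning with the main case.

\smallskip\noindent\emph{Case (II), Step 1: choice of a summand.}
Let $\chi$ be the character by which $\mu_r$ acts on $\omega$. Since $a\notin\Z$, it is non-trivial on the inertia group of $\wt D$. So $\chi$ does not occur in the cohomology of $\wt D$, and
\[\bH_\chi=H^n(\wt Y)_\chi=H^n(\wt U)_\chi.\]
By \eqref{eq:der}, $\nabla_\xi\omega=a\xi\omega/f$. If $f=u^p$ in a local coordinate $u$ on $\wt Y$, this form has order at least $ap-p+(p-1)=ap-1\geq0$ along $\wt D$. Thus both $\omega$ and $\nabla_\xi\omega$ lie in $F^n\bH_\chi$.

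Write $\bH_\chi=\bigoplus\bA_j\otimes T_j$ as in Theorem \ref{thm:Del}. Choose $j$ such that the component $\omega'$ of $\omega$ is non-zero, and drop $j$ from $\bA_j$, $\sA_j$ and $\psi_j$. Let $T\subset T_j^+$ be the smallest subspace such that $\omega'$ is a section of $\sA\otimes T$. For any basis $(t_i)$ of $T$, write $\omega'=\sum\omega_i\otimes t_i$. By minimality and \eqref{eq:top},
\begin{equation}\label{eq:plus}
\omega_i\neq0,\qquad\omega_i\in\sA^+,\qquad\nabla\omega_i\in\sA^+\otimes\Omega^1_V.
\end{equation}

The bundle $\bM\otimes\sO$ contains $\omega$, so $\bM\supset\bA\otimes T$. By Schur's lemma, the flat Hermitian form $(\sqrt{-1})^{n^2}\int\alpha\wedge\overline\beta$ on $\bA\otimes T$ is $\psi\otimes\psi_T$ for some Hermitian form $\psi_T$. It is positive definite on $\sA^+\otimes T\subset F^n$, so $\psi_T$ is positive definite. Hence no non-zero vector of $\bA\otimes T$ is orthogonal to $\bM$. Moreover $\det\bA$ is trivial, because $G$ acts on $\bA$ through a connected semisimple group.

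\smallskip\noindent\emph{Step 2: weights on $T$.}
The moments vanish on the eigenspaces other than $\bH_\chi$. So $\bH_{v,\kappa}$ is the sum of those eigenspaces and of sub-local systems $\bA_l\otimes T_{l,v,\kappa}$. In particular, for $t\in T_j$, the depth $\delta_v(t):=\delta_v(\alpha\otimes t)$ does not depend on $0\neq\alpha\in\bA$. Lemma \ref{lem:deep}, applied to $\bA\otimes T'$, gives
\[\sum_v\deg_{\delta_v}T'\geq\dim T'\qquad\text{for all }T'\subset T.\]

Put $o_v(t)=aw_v(f)+(a+\varepsilon)\delta_v(t)$, and take $(t_i)$ adapted to $\delta_v$. Extend the coordinate $t_i^\vee$ to $T_j$ as in \S\ref{ss:wt}. For $\alpha^\vee\in\bA^\vee$, extend $\alpha^\vee\otimes t_i^\vee$ by zero on the other summands of $\bH$. This functional annihilates $\bH_{v,\kappa}$ whenever $0\leq\kappa<\delta_v(t_i)$. Lemma \ref{lem:small} therefore gives
\begin{equation}\label{eq:van}
w_v(\omega_i)\geq o_v(t_i).
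\end{equation}
Since $\omega_i\neq0$, the weight $o_v$ is real-valued on $T$. By Lemma \ref{lem:val}(1),
\begin{equation}\label{eq:slope}
\sum_v\deg_{o_v}T'\geq\big(-a+(a+\varepsilon)\big)\dim T'=\varepsilon\dim T'\qquad\text{for all }T'\subset T.
\end{equation}

\smallskip\noindent\emph{Step 3: negativity.}
This step is an instance of the negativity of kernels of Kodaira--Spencer maps \cite{Zuo}; we give the direct argument. Let $\rho$ be the generic rank of the span of the $\omega_i$. Number them so that $\Omega=\omega_1\wedge\dots\wedge\omega_\rho\neq0$. This is a rational section of $\bigwedge^\rho\overline\sA$, where $\overline\sA$ is the canonical extension. Choose a smooth projective birational model $X_1\to X$ on which $\Omega$ generically spans a line subbundle $\sK$ of the pullback of $\bigwedge^\rho\overline\sA$.

The flat form induced by $\psi$ is positive definite on $\bigwedge^\rho\sA^+$. By \eqref{eq:plus}, this bundle contains $\Omega$ and all $\nabla_\xi\Omega$. The Levi form of $\log\psi(\Omega,\Omega)$ in the direction $\xi$ is
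\[\frac{\psi(\nabla_\xi\Omega,\nabla_\xi\Omega)\,\psi(\Omega,\Omega)-|\psi(\nabla_\xi\Omega,\Omega)|^2}{\psi(\Omega,\Omega)^2},\]
which is non-negative by the Cauchy--Schwarz inequality. So, for a local generator $\beta$ of $\sK$, the function $\log\psi(\beta,\beta)$ is plurisubharmonic over $V$.

Let $z$ be a local equation of the boundary. On sectors, the flat coordinates of $\beta$ are bounded by a power of $|\log|z||$. Hence $\log\psi(\beta,\beta)\leq O(\log|\log|z||)$. A plurisubharmonic function with this growth extends across the boundary. Thus $\sK^{-1}$ has a singular metric of semipositive curvature, and is pseudo-effective.

\smallskip\noindent\emph{Step 4: the contradiction.}
Let $w_v(B)$ be the valuation of a local equation of $B$. Choose a rational $\eta>0$ with $\eta\sum_vw_v(B)<\varepsilon$. Since $B$ is big, there is a non-zero section $\sigma$ of $\sK^{-q}(q\eta B)$ on $X_1$ for some $q\geq1$. The tensor
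\[\Xi=\sum_{i_1,\dots,i_\rho}(\omega_{i_1}\wedge\dots\wedge\omega_{i_\rho})\otimes t_{i_1}\otimes\dots\otimes t_{i_\rho}\]
does not depend on the basis $(t_i)$. It is a non-zero rational section of $\sK\otimes T^{\otimes\rho}$, regular over $V$. So $\Psi=\sigma(\Xi^{\otimes q})$ is a non-zero regular map $V_\C\to T^{\otimes\rho q}$.

Take a basis of $T$ adapted to $o_v$. By \eqref{eq:van}, the coordinate of $\Psi$ along a basis tensor of weight $o$ has valuation at least $o-q\eta w_v(B)$. Here we use that $\sK$ is a subbundle, so that valuations of its sections can be computed in $\bigwedge^\rho\overline\sA$.

Let $T''$ be the span of the values of $\Psi$. Composition with $\Psi$ identifies the dual of $T''$ with a subspace $R\subset\sO(V_\C)$. For each $v$, choose a basis $(t''_l)$ of $T''$ adapted to $o_v$, and let $(g_{v,l})$ be the dual basis of $R$. By \S\ref{ss:wt}, $g_{v,l}$ is a combination of coordinates of $\Psi$ of weight at least $o_v(t_l'')$. Theorem \ref{thm:FW} and \eqref{eq:slope} now give
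\[\sum_v\sum_lw_v(g_{v,l})\geq\Big(\rho q\varepsilon-q\eta\sum_vw_v(B)\Big)\dim R>0.\]
This contradicts Lemma \ref{lem:val}(2).

\smallskip\noindent\emph{Case (I).}
Here $\omega$ is a fixed holomorphic form on $Y$, and $\bH$ has fibres $H^n(Y,D_x)$, where $D_x=\{f_x=0\}$. Let $\bK$ be the kernel of $\bH\to H^n(Y,\C)$. It is the image of the boundary map $\partial\colon H^{n-1}(D_x)\to\bH$, and it is a polarizable variation of weight $n-1$. Write $\bK=\bigoplus\bA_j\otimes T_j$. Differentiating the integral of $\omega$ over a chain with moving boundary gives
\begin{equation}\label{eq:res}
\nabla_\xi\omega=\pm\,\partial\Res_{D_x}(\xi\omega/f)\in F^{n-1}\bK.
\end{equation}

Fix $v$ and a point $p\in Z_v$, and let $D_p\in|\sL|$ be its image. Since $F^nH^n(D_p)=0$, the class $[\omega]\in H^n(Y)$ is represented by a compact cycle in $Y\setminus D_p$. On this cycle, $|f_x|/\|f_x\|$ is bounded below for $x$ near $p$. The cycle therefore defines a multivalued flat section $\gamma$ of $\bH_{v,0}$ that lifts $[\omega]$.

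Let $\varphi\colon\bK\to\bA_j$ be a flat map that kills $\bK\cap\bH_{v,0}$. Two branches of $\gamma$ differ by an element of $\bK\cap\bH_{v,0}$, so $\sigma=\varphi(\omega-\gamma)$ is a single-valued holomorphic section of $\sA_j$. By \eqref{eq:top} and \eqref{eq:res}, $\nabla\sigma$ takes values in $\sA_j^+$. Hence $\psi_j(\sigma,\sigma)$ is plurisubharmonic, with Levi form $\psi_j(\nabla\sigma,\nabla\sigma)$.

This function is also bounded. Indeed, $V(\C)$ has a finite partition over whose pieces $(Y,D_x)$ is semialgebraically trivial, and on each piece the flat coordinates of $\omega$ are bounded, by Lemma \ref{lem:mass}. A bounded plurisubharmonic function on $V$ is constant, so $\varphi(\nabla\omega)=0$. Since $\bK$ is semisimple and $v$ was arbitrary, $\nabla\omega$ takes values in
\[\bK_0=\bK\cap\bigcap_{v\in S}\bH_{v,0}.\]

The map $V\to|\sL|$ is not constant, so the divisors $D_x$ sweep out a dense subset of $Y$. By generic smoothness, there are $x$, $\xi$ and a point of $D_x$ at which neither $\xi$ nor $\omega$ vanishes. Then $\beta=\Res_{D_x}(\xi\omega/f)$ is non-zero. The pairing of $\xi\omega/f\in\bM$ with $\nabla_\xi\omega\in\bK_0$ is a non-zero multiple of $\int_{D_x}\beta\wedge\overline\beta\neq0$.

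So some irreducible summand $\bB\subset\bK_0$ is not orthogonal to $\bM$. By irreducibility, none of its non-zero vectors is orthogonal to $\bM$. Its determinant is trivial by Theorem \ref{thm:Del}, and all of its depths are zero. This contradicts Lemma \ref{lem:deep}.
\end{proof}

\begin{corollary}[= Corollary \ref{B}]
For every smooth projective $k$-variety $Y$ and every $d\geq1$, only finitely many divisors in $|dK_Y|$ have good reduction outside $S$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{A} with $L=dK_Y$, $N=0$ and $a=1/d$.
\end{proof}

\begin{corollary}[= Corollary \ref{C}]
If $Y$ has geometric Picard number one and is not Fano, then $|\sL|^{\sm}$ is arithmetically hyperbolic for every $\sL$.
\end{corollary}

\begin{proof}
We may assume that $\dim|\sL|>0$, so that $\sL$ is ample. If $H^1(Y,\sO_Y)=0$, then $K_Y\sim_\Q aL$ for some $a$, and $a\geq0$ because $Y$ is not Fano. Otherwise the Albanese map is non-constant, and hence finite, since the Picard number is one. A suitable wedge of $n$ holomorphic one-forms is then non-zero, and Theorem \ref{A} applies with $a=0$.
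\end{proof}

\begin{remark}
Some hypothesis on $K_Y$ is needed, even when $Y$ has finitely many automorphisms. Let $Y$ be the blow-up of $\PP^2$ at four general points, and let $\sL$ be the pullback of $\sO(1)$. Then $|\sL|^{\sm}$ is the complement of four general lines in the dual plane, and it contains a copy of $\mathbb G_m$.
\end{remark}

\begin{remark}\label{rem:fano}
For hypersurfaces of degree $d$ in $\PP^n$, we would have $a=-(n+1)/d<0$. The derivative of $\omega$ then leaves the top step of the Hodge filtration, and Step 3 fails. Our argument does not prove the Shafarevich conjecture in that case.
\end{remark}

\end{document}
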